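# Level algebras with bad properties: the exact range of codimensions and types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boij and Zanello found level h-vectors of codimension three and type two that force the failure of the weak Lefschetz property. We show that the forced failure can be made linear in the socle degree. We determine all pairs (codimension, type) for which some level h-vector forces a failure, and all pairs for which some level h-vector is not unimodal. The main step is a proof that, in characteristic zero, every Gorenstein h-vector of codimension four is an SI-sequence.

## 1. Introduction

The field $k$ is algebraically closed of characteristic zero. Let $A=R/I$ be a standard graded Artinian algebra with h-vector $h=(1,h_1,\dots,h_e)$. It is *level* if its socle is $A_e$. Its *codimension* is $r=h_1$ and its *type* is $t=h_e$. Level of type one means Gorenstein.

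The algebra has the *weak Lefschetz property* (WLP) if multiplication by some linear form has maximal rank in every degree. A level h-vector *forces failure of the WLP* if no level algebra with that h-vector has the WLP. Every non-unimodal level h-vector does so. An *SI-sequence* is a symmetric h-vector whose first difference is an O-sequence up to degree $\lfloor e/2\rfloor$.

### Previous results

- Boij and Zanello [BZ, Theorems 3.1 and 4.1] constructed h-vectors with $(r,t)=(3,2)$ that force failure of the WLP, for odd $e\ge9$ and even $e\ge12$. They realized them by reduced points in $\mathbf P^3$. Their argument shows that maximal rank fails by at least one.
- The WLP always holds for $r\le2$ [HMNW]. Gorenstein h-vectors with $r\le3$ are SI-sequences [St]. Every SI-sequence is the h-vector of a Gorenstein algebra with the WLP [Ha].
- Non-unimodal level h-vectors exist for $r\ge5$ and every $t$, for $r=4$ and every $t\ge3$, and for $r=3$ and every $t\ge5$. This is due to Bernstein–Iarrobino [BI] and to Weiss [We], who built on ideas of Iarrobino and Zanello [Za1]. The five remaining cases $(3,2),(3,3),(3,4),(4,1),(4,2)$ are listed as open in [We, Chapter 1]; see also [Za2].
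- For $(4,1)$, the SI property was known when $h_2\le7$ [IS] and when $h_4\le33$ [MNZ]. Unimodality was known when $h_4\le34$ [SS].
- By [Ia2, Za2], the only pair for which log-concavity of all level h-vectors was undecided is $(3,2)$.

### New results

**Theorem A.**

1. There is a level h-vector of codimension $r$ and type $t$ that forces failure of the WLP if and only if $r\ge5$, or $r\in\{3,4\}$ and $t\ge2$.
2. There is a non-unimodal level h-vector of codimension $r$ and type $t$ if and only if $r\ge5$, or $r=4$ and $t\ge2$, or $r=3$ and $t\ge5$.

This follows from the known results above and the next four theorems.

**Theorem B.**

1. Let $a\ge1$ and $\lfloor 2e/3\rfloor-\lfloor e/2\rfloor\ge2a$, which holds whenever $e\ge12a$. There is a reduced level set of points in $\mathbf P^3$ whose h-vector $h=(1,3,\dots,h_e=2)$ has the following property. For every Artinian level algebra $A$ with h-vector $h$, every linear form $\ell$, and every $d$ with $\lfloor e/2\rfloor+a\le d\le\lfloor2e/3\rfloor-a$, both the kernel and the cokernel of $\ell:A_d\to A_{d+1}$ have dimension at least $a$.
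2. For every $t\ge2$, some level h-vector of codimension three and type $t$ forces failure of the WLP.

The case $a=1$ of part 1 is the failure found in [BZ]. Linear growth in $e$ is the largest possible order, because the cokernel for general $\ell$ has dimension at most $d+2$.

**Theorem C.** The Gorenstein h-vectors of codimension four are exactly the SI-sequences with $h_1=4$. In particular, they are unimodal.

**Theorem D.** Level h-vectors of codimension three and type at most four are unimodal. Those of type two are log-concave.

**Theorem E.** Let $\delta_0,\dots,\delta_n$ be integers with $\delta_{i+1}\le\delta_i+1$. There are a level h-vector of codimension four and type two and a degree $d$ such that $h_{d+i}-h_{d+i-1}=\delta_i$ for $0\le i\le n$. Thus such h-vectors can have arbitrarily many valleys, of arbitrary depth.

We do not decide whether every individual Gorenstein algebra of codimension three has the WLP.

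## 2. Preliminaries

For a graded module $X$, write $h_X(i)=\dim X_i$ and $\Delta h_X(i)=h_X(i)-h_X(i-1)$. Macaulay's bound for growth from degree $i$ is written $N^{\langle i\rangle}$. We use inverse systems freely, with $\circ$ denoting differentiation.

**Lemma 2.1.** Let $B$ be a graded quotient of $k[x_1,\dots,x_r]$, with $r\ge3$, and let $i\ge0$.

(a) $\Delta h_B(i)\le\frac{r-1}{i+r-1}\,h_B(i)$.

(b) If the quotient of $B$ by $r-2$ general linear forms has dimension $\gamma$ in degree $i$, then $h_B(i)\ge\binom{\gamma+r-2}{r-1}$.

*Proof.* Pass to the reverse lexicographic generic initial ideal, which is strongly stable. Call the monomials outside it standard.

(a) Count the pairs $(m,x_\nu)$ with $mx_\nu$ standard of degree $i$, weighted by the exponent of $x_\nu$ in $mx_\nu$. This gives $i\,h_B(i)\le(i+r-1)h_B(i-1)$.

(b) Exactly $\gamma$ monomials of degree $i$ in $x_1,x_2$ are standard. By strong stability, every monomial of degree $i$ with $x_1$-exponent less than $\gamma$ is standard. These include the products of $x_r^{i-\gamma+1}$ with all monomials of degree $\gamma-1$. ∎

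We also use the formula for non-commutative rank [FR, IQS].

**Fact 2.2.** Let $\mathcal B$ be a linear space of maps $U\to W$ of finite-dimensional vector spaces. For some $n\ge1$, there is an $n\times n$ matrix with entries in $\mathcal B$ whose rank, as a map $U^n\to W^n$, is
$$n\Big(\dim U-\max_{U'\subseteq U}(\dim U'-\dim\mathcal BU')\Big).$$

The rectangular case follows from the square case by padding with zeros.

In the next lemma and in Section 3, $L$ denotes a general line in $\mathbf P^3$.

**Lemma 2.3.** Let $\mathcal E$ be a torsion-free coherent sheaf on $\mathbf P^3$ with $\mathcal E(j)|_L=\bigoplus_{\nu=1}^{\rho}\mathcal O_L(p_\nu-1)$, where $p_1\ge\dots\ge p_\rho\ge1$.

(a) We have
$$h^0(\mathcal E(j))-h^0(\mathcal E(j-1))\le\sum\binom{p_\nu+1}{2},\qquad h^0(\mathcal E(j-1))\le\sum\binom{p_\nu+1}{3}.$$

(b) Suppose $\mathcal E$ is reflexive, and $\rho=1$ or $p_1\ge p_2+2$. Then $\mathcal E$ has a subsheaf $\mathcal O(p_1-1-j)$ whose quotient is torsion-free with splitting numbers $p_2,\dots,p_\rho$.

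*Proof.* (a) The restriction of $\mathcal E$ to a general plane $H\supset L$ is torsion-free. The first difference of $h^0(\mathcal E(i))$ is at most $h^0(\mathcal E(i)|_H)$. The first difference of the latter is at most $h^0(\mathcal E(i)|_L)=\sum\max(0,p_\nu+i-j)$. Sum over $i$.

(b) This is the Grauert–Mülich argument [OSS, II.2]. Let $Y$ be the variety of pairs $(x,L)$ with $x\in L$, where $L$ avoids the singularities of $\mathcal E$ and has the generic splitting. The projection $\pi:Y\to\mathbf P^3$ is smooth, and its nonempty fibres are irreducible.

The top summands form a line subbundle $\mathcal N\subseteq\pi^*\mathcal E(j)$. Its derivative along the fibres is a map $\mathcal N\otimes T_\pi\to\pi^*\mathcal E(j)/\mathcal N$. This map vanishes, since $T_\pi|_L=\mathcal O_L(-1)^2$ and $p_1-1>p_\nu$ for $\nu\ge2$. Hence $\mathcal N$ descends to the open set $\pi(Y)$, which contains general lines. Its saturated extension in $\mathcal E(j)$ is reflexive of rank one, so it is $\mathcal O(p_1-1)$. ∎

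## 3. Gorenstein algebras in four variables

Let $R=k[x_1,\dots,x_4]$, and let $A=R/I$ be Artinian Gorenstein of socle degree $e$, with Hilbert function $h$. We allow $I_1\ne0$.

Migliore, Nagel and Zanello [MNZ] use induction through $A/(0:f)$ when $I_j$ has a common factor $f$. The following notion replaces the common factor.

**Definition.** An *envelope in degree $j\ge0$* is a torsion-free coherent sheaf $\mathcal E$ on $\mathbf P^3$, together with a map $\varphi:\mathcal E\to\mathcal O$, such that
$$I_i\subseteq\varphi\big(H^0(\mathcal E(i))\big)\quad\text{for all } i\le j.$$
Its *size* is $h^0(\mathcal E(j)|_L)$. Let $D_j$ be the least size of an envelope in degree $j$, and put $c_j=j+1-D_j$.

Taking $\mathcal E=\mathcal O$ shows that $c_j\ge0$. We have $D_j=0$ exactly when $I_j=0$. An envelope in degree $j$ is also one in degree $j-1$, and its size there is strictly smaller unless it was already zero. Therefore
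$$c_j=0\ \Longrightarrow\ c_i=0\ \text{ for all } i\ge j.\tag{1}$$

**Proposition 3.1.** If $1\le j\le e$ and $I_j\ne0$, then $\Delta^2h(j+1)\le c_j+c_{e+1-j}$.

*Proof.* For a coherent sheaf put $\lambda=\operatorname{rank}+\deg$. This function is additive, and it is nonnegative on torsion sheaves.

The bundle $\mathcal M=\ker(R_1\otimes\mathcal O\to\mathcal O(1))$ has rank $3$ and degree $-1$. So $\lambda(\mathcal M)=2$ and $\lambda(\wedge^2\mathcal M)=1$. Consider the Koszul maps
$$\beta_i:A_{i-1}\otimes\wedge^2\mathcal M\to A_i\otimes\mathcal M,\qquad\mathcal C_i=\operatorname{coker}\beta_i.$$
By additivity,
$$\Delta^2h(j+1)=\big(h_{j+1}-\lambda(\mathcal C_j)\big)+\lambda(\ker\beta_j).\tag{2}$$

The sequence
$$R_{i-1}\otimes\wedge^2\mathcal M\to R_i\otimes\mathcal M\to R_{i+1}\otimes\mathcal O\to\mathcal O(i+1)\to0$$
is exact, since at each point it is part of the Koszul resolution of that point. Put
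$$\mathcal F_i=\operatorname{coker}\big(I_i\otimes\mathcal M\to(R_1I_i)\otimes\mathcal O\big),\qquad n_i=\dim R_{i+1}/R_1I_i\ge h_{i+1}.$$
Dividing by the image of $I_i\otimes\mathcal M$ gives an exact sequence
$$0\to\mathcal C_i\to\mathcal F_i\oplus\mathcal O^{n_i}\to\mathcal O(i+1)\to0.\tag{3}$$

Let a bar denote the quotient by torsion. We claim that $\mathcal E=\overline{\mathcal F}_i(-i-1)$, with its natural map to $\mathcal O$, is an envelope in degree $i$. Indeed, multiplication by $v\in I_s$, for $s\le i$, induces a map
$$\mathcal O(i+1-s)=\operatorname{coker}(R_{i-s}\otimes\mathcal M\to R_{i+1-s}\otimes\mathcal O)\to\mathcal F_i.$$
This gives a section of $\mathcal E(s)$ that maps to $v$.

Moreover $\mathcal F_i$ is a quotient of $I_i\otimes\mathcal O(1)$, so $\mathcal E(i)$ is globally generated. The size of $\mathcal E$ is therefore $\lambda(\mathcal E(i))=\deg\overline{\mathcal F}_i$. Hence
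$$\deg\overline{\mathcal F}_i\ge D_i.\tag{4}$$

Since $I_j\neq0$, the sheaf $\mathcal F_j$ has positive rank. So $\lambda(\mathcal F_j)\ge D_j+1$, and (3) gives
$$h_{j+1}-\lambda(\mathcal C_j)\le j+2-\lambda(\mathcal F_j)\le c_j.$$

Put $d=e+1-j$. The perfect pairings $A_i\times A_{e-i}\to k$ and $\mathcal M\times\wedge^2\mathcal M\to\mathcal O(-1)$ identify the transpose of $\beta_j$ with $\pm\beta_d(1)$. Thus $\ker\beta_j\cong\mathcal C_d^*(-1)$. By (3) and (4),
$$\lambda(\ker\beta_j)=-\deg\overline{\mathcal C}_d=d+1-\deg\overline{\mathcal F}_d\le c_d.$$
Now apply (2). ∎

**Proposition 3.2.** Assume that every Artinian Gorenstein quotient of $R$ of socle degree less than $e$ has a unimodal Hilbert function. If $1\le j\le e/2+1$ and $c_j>0$, then
$$\Delta h(j)\ge\binom{j+2}{2}-\binom{j+2-c_j}{2}>0.$$

*Proof.* Put $D=D_j\le j$. Suppose the inequality fails, that is, $\Delta h_I(j)>\binom{D+1}{2}$. Then $I_j\ne0$, so $D\ge1$.

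Take an envelope $(\mathcal E,\varphi)$ of size $D$. Replace $\mathcal E$ by the subsheaf generated by $H^0(\mathcal E(j))$, which has the same sections in degrees at most $j$. Then replace it by its double dual. Neither step increases the size. So we may assume that $\mathcal E$ is reflexive and
$$\mathcal E(j)|_L=\bigoplus\mathcal O_L(p_\nu-1),\qquad p_1\ge p_2\ge\dots\ge1,\qquad\sum p_\nu=D.$$
Put $p=p_1$, $u=D-p$ and $\varepsilon=\sum_{\mu<\nu}p_\mu p_\nu\ge pu$.

Let $K=\varphi(H^0_*(\mathcal E))\subseteq R$, and let $P=(K+I)/I$, an ideal of $A$. For $i\le j$ we have $P_i=K_i/I_i$. Since $\ker\varphi$ is torsion-free, $h^0((\ker\varphi)(i))$ is nondecreasing in $i$. So Lemma 2.3(a) gives $\Delta h_K(j)\le\sum\binom{p_\nu+1}2$, and we obtain
$$h_P(j-1)-h_P(j)>\varepsilon,\qquad h_P(j-1)\le\sum\binom{p_\nu+1}{3}\le\binom{D+1}3.\tag{5}$$

For every ideal $Q$ of $A$, Gorenstein duality pairs $Q$ with the algebra $A/(0:Q)$. In particular, $h_Q(i)=h_{A/(0:Q)}(e-i)$.

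*Step 1: $p>2u$.* Apply Lemma 2.1(a) to $A/(0:P)$ in degree $e+1-j\ge D-1$. With (5), this gives
$$\varepsilon<\frac{3h_P(j-1)}{D+2}\le\frac1{2D}\sum p_\nu^3.$$
Since $2\varepsilon=\sum p_\nu(D-p_\nu)$, this is impossible if all $p_\nu\le D/2$. So $p>u$.

Next, $\sum p_\nu^3\le p^3+u^3=D(p^2-pu+u^2)$. Hence $2pu<p^2-pu+u^2$, which says $(p-u)(p-2u)>u^2$. Thus $p>2u$.

*Step 2: a principal ideal limits the decrease.* By Step 1, Lemma 2.3(b) applies. It gives a subsheaf $\mathcal O(-a)\subseteq\mathcal E$ with $a=j+1-p\ge u+1$. The restriction of $\varphi$ to this subsheaf is a form $f\in K_a$, possibly zero. Lemma 2.3(a), applied to $\mathcal E/\mathcal O(-a)$, gives
$$h_P(j-1)\le h_{fA}(j-1)+u^3/6.$$

The ideal $fA$ is either zero or a shift of the Gorenstein algebra $A/(0:f)$, which has socle degree $e-a<e$. So $h_{fA}$ is unimodal and symmetric about $(e+a)/2$. As $2(j-1)\le e$, we get $h_{fA}(j-1)\le h_{fA}(j-1+s)$ for $0\le s\le a$. Consequently every ideal $Q$ with $fA\subseteq Q\subseteq P$ satisfies
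$$h_Q(j-1)-h_Q(j-1+s)\le u^3/6\qquad(0\le s\le a).\tag{6}$$
If $u=0$, the case $Q=P$, $s=1$ contradicts (5). So assume $u\ge1$. We will construct an ideal $Q$ that violates (6).

*Step 3: the choice of $Q$.* Among the subspaces $U$ with $(fA)_{j-1}\subseteq U\subseteq P_{j-1}$, choose one that maximizes
$$\dim U-\dim\big(R_1U+(fA)_j\big).$$
Put $Q=fA+AU$ and $\sigma_s=h_Q(j-2+s)-h_Q(j-1+s)$. Comparing $U$ with $P_{j-1}$ and using (5), we get $\sigma_1>pu$.

The module $W=Q/fA$ is generated in degree $j-1$. By the choice of $U$, the maximum of $\dim U'-\dim R_1U'$ over subspaces $U'\subseteq W_{j-1}$ is attained at $W_{j-1}$. By Fact 2.2, for some $n$, a general $n\times n$ matrix $\Lambda$ of linear forms maps $W_{j-1}^n$ onto $W_j^n$. Hence $W^n/\Lambda W^n$ vanishes in all degrees at least $j$.

*Step 4: if $s\ge1$ and $\sigma_1,\dots,\sigma_{s-1}\ge0$, then*
$$\sigma_s-\sigma_{s+1}\le(p+s)+(D-1).\tag{7}$$
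Put $i=j+s$, so the left side is $\Delta^2h_Q(i)$. Take a general pair $(\Lambda,\ell)$, where $\ell$ is a linear form. These two operators commute on $Q^n$. The Euler characteristic of their Koszul complex gives
$$n\,\Delta^2h_Q(i)\le\dim\big(Q^n/(\Lambda Q^n+\ell Q^n)\big)_i+\dim\{v\in Q^n_{i-2}:\Lambda v=\ell v=0\}.$$

By Step 3 and right exactness, the first term is at most the corresponding term for $fA$. By semicontinuity, we may bound that term by specializing $\Lambda$ to $\ell'\cdot\mathrm{Id}$, with $\ell'$ a general linear form. Since $fA$ is generated by one element of degree $a$, the result is at most $n(i-a+1)=n(p+s)$.

The same specialization bounds the second term by $n\gamma$, where $\gamma=\dim(0:_Q(\ell,\ell'))_{i-2}$. By duality, $\gamma$ is the dimension in degree $e-i+2$ of the quotient of $A/(0:Q)$ by $\ell$ and $\ell'$. Lemma 2.1(b) and (5) give
$$\binom{\gamma+2}{3}\le h_Q(i-2)\le h_Q(j-1)\le\binom{D+1}{3}.$$
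So $\gamma\le D-1$, which proves (7).

*Step 5: the contradiction.* Put $m=\lceil u/3\rceil\le a$. For $1\le s<m$, the right side of (7) is less than $2p+4u/3<3p$. By induction on $s$,
$$\sigma_s>p\big(u-3(s-1)\big)>0\qquad(1\le s\le m).$$
Summing, we get
$$h_Q(j-1)-h_Q(j-1+m)>\frac{pmu}{2}\ge\frac{pu^2}{6}>\frac{u^3}{6}.$$
This contradicts (6). ∎

**Proof of Theorem C.** By [Ha], it suffices to show that $h$ is an SI-sequence. We use induction on $e$. The case $e=0$ is trivial, and the induction hypothesis makes Proposition 3.2 available. Put $g_i=\Delta h(i)$, so that $g_{e+1-i}=-g_i$.

Suppose $g_j<0$ for some $1\le j\le e/2$. Then $I_j\ne0$, and $c_j=0$ by Proposition 3.2. By (1) and Proposition 3.1, $g_{i+1}\le g_i$ for $j\le i\le e-j$. Hence $-g_j=g_{e+1-j}\le g_j$, a contradiction. So $h$ is unimodal.

It follows that $g_m\le0$ for $m=\lfloor e/2\rfloor+1$. By Proposition 3.2 and (1), $c_i=0$ for all $i\ge m$.

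Now let $1\le j<\lfloor e/2\rfloor$. We must show that $g_{j+1}\le g_j^{\langle j\rangle}$. This is clear if $I_j=0$. Otherwise $c=c_j\le j$, and Proposition 3.1 gives $g_{j+1}\le g_j+c$. We also have
$$g_j\ge N_c:=\binom{j+1}{j}+\binom{j}{j-1}+\dots+\binom{j+2-c}{j+1-c}.$$
This is Proposition 3.2 if $c>0$, and unimodality if $c=0$. The function $N\mapsto N^{\langle j\rangle}$ is strictly increasing, so $N^{\langle j\rangle}-N$ is nondecreasing. Its value at $N_c$ is $c$. Therefore $g_j^{\langle j\rangle}\ge g_j+c\ge g_{j+1}$. ∎

## 4. Codimension three and small type

Let $R=k[x_1,x_2,x_3]$, and let $A=R/I$ be level of type $t$, with minimal resolution
$$0\to F_3=R(-e-3)^t\to F_2\to F_1\to R.$$
Let $M$ be the dual module, graded by $M_i=(A_{e-i})^*$. It is a quotient of $R^t$, presented by the transpose of $F_3\to F_2$. A submodule $Z\subseteq M$ is dual to a quotient algebra $B$ of $A$, with $h_B(e-i)=h_Z(i)$.

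Fix $2\le d\le e$ with $I_d\ne0$ and $\Delta^2h(d)>0$, and put $j=e-d$. Let $\widehat M$ be the quotient of $R^t$ by the relations of $M$ of degree at most $j+2$. It agrees with $M$ up to degree $j+2$. Let $\kappa$ be its rank, let $T$ be its torsion submodule, and put $V=\widehat M/T$.

The module $V$ is torsion-free of rank $\kappa$ and is generated in degree zero. For a nonzero linear form $\ell$, the module $V/\ell V$ has rank at least $\kappa$ over $R/(\ell)$. Hence, for $i\ge0$,
$$h_V(i)\ge\kappa\binom{i+2}{2},\qquad\Delta h_V(i)\ge\kappa(i+1),\qquad h_T(i)\le(t-\kappa)\binom{i+2}2.\tag{8}$$

**Lemma 4.1.** We have $\kappa\ge1$. If $\kappa=1$, then $\Delta^2h(d)=1$, and the greatest common divisor $f$ of $I_d$ has degree $a\ge\Delta h(d)+j+2$.

*Proof.* Let $F_i'\subseteq F_i$ be the summand generated in degrees at most $d$. Let $H_2,H_1,H_0$ be the homology modules of $F_2'\to F_1'\to R$, with Hilbert polynomials $P_2,P_1,P_0$.

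The Hilbert function of $R(-b)$ equals its Hilbert polynomial in degrees at least $b-2$. So $h$ agrees with $P_0-P_1+P_2$ at $d-2$, $d-1$ and $d$. Here $P_0$ is linear with slope $a$, and
$$H_2=\ker(F_3\to F_2/F_2')=\operatorname{Hom}(\widehat M,R)(-e-3).$$
Therefore $0<\Delta^2h(d)=\kappa-\operatorname{rank}H_1$.

If $\kappa=1$, then $H_1$ is torsion, so $P_1$ is linear with nonnegative slope. Also $\operatorname{Hom}(\widehat M,R)\subseteq R^t$ is reflexive of rank one, hence isomorphic to $R(-c)$ with $c\ge0$. So $\Delta P_2(d)=-(j+2+c)$, and $\Delta h(d)\le a-(j+2)$. ∎

**Proof of Theorem D.** *Unimodality.* Suppose that $t\le4$ and $h$ is not unimodal. Choose $d$ with $h_{d-2}\ge h_{d-1}<h_d$. Then the setting above applies.

Let $B$ be dual to the image of $T$ in $M$. By (8),
$$\Delta h_B(d)=h_T(j)-h_T(j+1)=\Delta h(d)+\Delta h_V(j+1)\ge\kappa(j+2)+1.$$
So $(B/\ell B)_d$ has at least this dimension. Lemma 2.1(b) and (8) give
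$$\kappa^2\binom{j+2}{2}<h_B(d)=h_T(j)\le(t-\kappa)\binom{j+2}{2}.$$
Thus $\kappa^2+\kappa<t$, which forces $\kappa=1$. By Lemma 4.1, $a\ge j+3$.

Let $Z=(0:_Mf)$, the dual of $A/fA$. For $i\ge j$, the space $Z_i$ is dual to $(R/(f))_{e-i}$. A general linear form $\ell$ is a nonzerodivisor on $R/(f)$, so $Z_{i+1}=\ell Z_i$ for $i\ge j$.

Let $\overline Z_j$ be the image of $Z_j$ in $V_j$. Then $R_1\overline Z_j\subseteq\ell\overline Z_j$. Suppose $\overline Z_j\neq0$, and let $\ell'$ be a linear form independent of $\ell$. Then $\ell'/\ell$ acts on $\overline Z_j$ and has an eigenvector there, which contradicts the torsion-freeness of $V$. Hence $Z_j\subseteq T_j$, and also $Z_{j+2}=\ell^2Z_j\subseteq T_{j+2}$.

The second inclusion gives
$$\dim R_{j+2}\le h_V(j+2)\le h_{d-2}-h_Z(j+2)=\dim(fA)_{d-2}\le\dim R_{d-2-a}.$$
So $d-a\ge j+4$. The first inclusion now gives
$$h_T(j)\ge\dim(R/(f))_d=\sum_{s=1}^{a}(d-a+1+s)\ge\frac{(j+3)(3j+14)}{2}>3\binom{j+2}{2}.$$
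This contradicts (8).

*Log-concavity.* Let $t=2$. The inequality $h_{d-1}^2\ge h_{d-2}h_d$ is clear if $I_d=0$ or $\Delta^2h(d)\le0$. Otherwise the setting above applies. If $\kappa=2$, then $\widehat M=R^2$ and the inequality is again clear. So assume $\kappa=1$. Then $\Delta^2h(d)=1$.

The kernel of $R^2\to V$ is reflexive of rank one, hence free. So $T$ is cyclic, and the algebra $B$ dual to its image in $M$ is zero or Gorenstein of socle degree at most $e$.

By (8), $h_{d-2}\ge h_V(j+2)\ge\dim R_{j+2}$. Thus $d\ge j+4$, and in particular $d>e/2$. Since $h_B$ is symmetric and unimodal [St], we have $h_B(d-1)\ge h_B(d)$, that is, $h_T(j+1)\ge h_T(j)$. By (8) again, $s:=h_{d-1}-h_d\ge j+2$. Finally $h_{d-2}=h_{d-1}+s+1$, so
$$h_{d-1}^2-h_{d-2}h_d=s(s+1)-h_{d-1}\ge(j+2)(j+3)-2\dim R_{j+1}=0.\qquad∎$$

## 5. Type two in codimension four

As in [BI, Za1, We], we superpose an increasing Hilbert function and a decreasing one. Here both generators contribute to the increasing part.

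**Proof of Theorem E.** Let $R=k[w,x,y,z]$ act on $S=k[W,X,Y,Z]$, and put $S'=k[X,Y,Z]$. Take $m$ large and $e=9m$. Set
$$v_{4m+1-i}=5m+i+1-\delta_i\qquad(0\le i\le n),$$
and extend $v_s$ as a constant on each side of this range. By the hypothesis on the $\delta_i$, the sequence $v_s$ is nonincreasing in $s$. So $g_s=\min(2s+1,v_s)$ is an O-sequence. It begins $1,3,5$, and $g_s=v_s$ for $s\ge4m+1-n$.

By [Ha], there is a form $T\in S_{e-1}$ whose apolar algebra has Hilbert function $h_T$ with $\Delta h_T(s)=g_s$ for $s\le(e-1)/2$. Since $h_T(2)=9$, a nonzero quadric $q$ annihilates $T$. Choose coordinates so that $w\nmid q$.

As $w$ is a nonzerodivisor on $R/(q)$, there is $G_2\in S_e$ with $q\circ G_2=0$ and $w\circ G_2=T$. As $q$ acts surjectively on $S'$, there are $F,G_1\in S'_e$ such that $q\circ F$ and $q\circ G_1$ are general forms in $S'_{e-2}$. Let $N$ be the inverse system generated by $F$ and $G_1+G_2$. It defines a level algebra of type two.

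The module $N$ contains those two general ternary forms. By [Ia1], their derivatives span $S'_d$ whenever $2\binom{e-d}{2}\ge\binom{d+2}{2}$. For large $m$ this holds for all $d\le5m+n$. In these degrees, the kernel of $w$ on $N_d$ is $S'_d$, and its image is $R_{e-d}\circ T$. Hence
$$h_d=\binom{d+2}{2}+h_T(e-d)\qquad(d\le5m+n).$$
So $h_1=4$, and $\Delta h(5m+i)=5m+i+1-g_{4m+1-i}=\delta_i$. ∎

## 6. Forced failure of the WLP in codimension three

**Proof of Theorem B(1).** We adapt the construction of [BZ, §4], replacing its two planes by surfaces of degree $a$.

*The points.* The hypothesis implies $e+3\ge12a$. Write $e+3=s_0+s_1+s_2$ with $s_0\le s_1\le s_2\le s_0+1$. Put
$$q_1=\lfloor s_1/2\rfloor,\quad q_2=\lceil s_1/2\rceil,\quad q_0=s_0-q_1,\quad q_3=s_2-q_2.$$
In $k[x_0,x_1,x_2]$, choose general forms $w_i$ of degree $q_i$ and $z_i$ of degree $s_i-a$. Put
$$f=z_1w_3-z_2w_1,\qquad g=z_0w_2-z_1w_0.$$
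Their degrees add up to $e+3-2a$ and differ by at most one. The maximal minors of
$$\begin{pmatrix}z_0&z_1&z_2\\ w_0w_1&w_1w_2&w_2w_3\end{pmatrix}$$
are $m_0=w_2f$, $m_1=w_0f+w_3g$ and $m_2=w_1g$, with $\deg m_i=e+3-a-s_i$. Let $J=(m_0,m_1,m_2)$.

Let $\Sigma\subset\mathbf P^2$ be the finite set where the second row vanishes. At a point outside $\Sigma$, the value of $(f,g)$ depends linearly and surjectively on the $z_i$, and locally $J=(f,g)$. At a point of $\Sigma$, exactly two of the $w_i$ vanish, and they meet transversally. There one of $f,g$ is a unit, and the formulas for the $m_i$ show that these two $w_i$ generate $J$ locally. By generic smoothness, $(f,g)$ and $J$ both define reduced finite sets in $\mathbf P^2$.

Now work in $R'=k[x_0,\dots,x_3]$. Choose general forms $\xi,\eta$ of degree $a$, and put
$$C=(\xi,f,g),\qquad I'=\eta C+J.$$
Since $J\subseteq C$ and $\eta$ is a nonzerodivisor modulo $J$, there are exact sequences
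$$0\to(R'/C)(-a)\to R'/I'\to R'/(J,\eta)\to0,\tag{9}$$
$$0\to J(-a)\to C(-a)\oplus J\to I'\to0.\tag{10}$$
By Bertini's theorem, $C$ and $(J,\eta)$ define disjoint reduced sets of points. By (9), $R'/I'$ is Cohen–Macaulay, and its degree is the total number of these points. So $I'$ is the ideal of their union. It contains no linear form.

*Levelness.* By the Hilbert–Burch theorem, $J$ has two minimal syzygies, of degrees $e+3-2a$ and $e+3-a$. The first is $z_0m_0-z_1m_1+z_2m_2=0$. Written in terms of $f$ and $g$, it is the Koszul syzygy $g\cdot f-f\cdot g=0$, which is a minimal syzygy of $C$. The second maps to zero in $\operatorname{Tor}_1(C,k)$ for degree reasons. The map $J(-a)\to J$ in (10) is multiplication by $\eta$, so it is zero on Tor.

The long exact sequence of (10) therefore gives $\operatorname{Tor}_2(I',k)=k(-e-3)^2$. So the points are level of type two, with socle degree $e$.

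The same sequence gives the degrees of $\operatorname{Tor}_1(I',k)$. Subtracting them from $e+3$, we find the relations of the dual module $M$ of an Artinian reduction. There is one of degree $a$ and one of degree $2a$. All the others have degrees among $\deg f,\deg g,s_0,s_1,s_2$, each of which is at least $4a$. Together with $\xi\eta\in I'$, this gives
$$h_{2a}<\binom{2a+2}2,\qquad h_{e-a}=2\binom{a+2}2-1,\qquad h_{e-2a}\ge2\binom{2a+2}2-\binom{a+2}2-1.\tag{11}$$

Let $b(i)$ be the Hilbert function of a plane curve of degree $a$, so that $\Delta b(i)=a$ for $i\ge a-1$. The h-vector of $R'/(J,\eta)$ equals $b$ in degrees below $\min\deg m_i=\lfloor2e/3\rfloor+2-a$. The h-vector of $R'/C$ is symmetric with socle degree $e-a$, and it equals $b$ in degrees below $\min(\deg f,\deg g)$. So (9) gives
$$h_d=b(d)+b(e-d)=a(e+3-a)\qquad\text{for }\lfloor e/2\rfloor+a\le d\le\lfloor2e/3\rfloor+1-a.\tag{12}$$

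*The failure is forced.* Let $A=R/I$ be any level algebra in three variables with h-vector $h$, and let $F,G$ generate its inverse system. By (11), $I$ contains a nonzero form $Q$ of degree $2a$, and $F,G$ satisfy a nonzero relation $v\in R_a^2$. Also by (11), the space of relations of degree $2a$ has dimension at most $\dim R_a+1$. Hence its subspaces $R_av$ and $Q\cdot k^2$ meet nontrivially.

After a change of basis of $\langle F,G\rangle$, we therefore have $v=(p,0)$ and $Q=pp'$, with $p,p'\in R_a$. That is,
$$p\circ F=0,\qquad pp'\circ G=0.$$
The rank of $\ell:A_d\to A_{d+1}$ is the dimension of $R_{e-1-d}\circ\langle\ell\circ F,\ell\circ G\rangle$. On this space, the kernel of $p$ has dimension at most $b(d)$. The image of $p$ is $R_{e-1-d}\circ(p\ell\circ G)$. It has dimension at most $b(e-1-d)$, because $p'$ annihilates $p\ell\circ G$.

In the stated range of $d$, (12) shows that the rank is at most $h_d-a=h_{d+1}-a$. ∎

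**Proof of Theorem B(2).** Take $m$ large compared with $t$, and put $e=10m$ and $j=3m$. Start from a general Artinian reduction of the example above with $a=1$. Its ideal contains a reduced conic. Up to degree $j+1$, its dual module agrees with $R/(p)\oplus R/(pp')$. So $h_{e-i}=3i+2$ for $i\le j+1$.

As long as $h_{7m-1}<14m-1$, some form of degree $7m-1$ in the ideal is nonzero at some point of the conic. Adjoin to the inverse system the $e$-th power of the linear form dual to that point. This keeps the conic in the ideal. It raises $h_d$ by one for $7m-1\le d\le e$, and by at most one in the other degrees.

After $t-2$ such steps, we have a level h-vector of codimension three and type $t$ with
$$h_2\le5,\qquad h_{e-j}=3j+t,\qquad h_{e-j-1}=3j+3+t.$$
By (12), $e+2\le h_d\le e+t$ for $5m<d\le6m$. So $h_{d-1}\ge h_d$ for some $d\le6m$. Fix such a $d$.

Let $A=R/I$ be any level algebra with this h-vector. Let $M$ be its dual module, graded as in Section 4, and let $\widehat M$ be the quotient of $R^t$ by the relations of degree at most $j$. We have $(3j+t)^{\langle j\rangle}=3j+3+t$. Macaulay's bound and Gotzmann's persistence theorem hold for modules generated in degree zero [Ga]. Hence $\widehat M$ agrees with $M$ up to degree $j+1$, and its Hilbert polynomial is $3i+t$.

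A nonzero quadric $Q\in I$ annihilates $\widehat M$. Since $\widehat M$ has odd multiplicity, $Q$ is reducible, say $Q=\ell_1\ell_2$. The ranks of $\widehat M/\ell_i\widehat M$ over $R/(\ell_i)$, for $i=1,2$, add up to at least three. We may assume that the first is at least two. Then $\dim(M/\ell_1M)_{j+1}\ge2(j+2)$, and so
$$\dim(A/\ell_1A)_{e-j}=\dim(0:_M\ell_1)_j\ge2(j+2)-3=6m+1.$$

A quotient of a polynomial ring in two variables with a relation of degree at most $6m$ has all its components of dimension at most $6m$. Hence $A/\ell_1A$ agrees with $R/(\ell_1)$ up to degree $6m$. It follows that no linear form maps $A_{d-1}$ onto $A_d$. Since $h_{d-1}\ge h_d$, the WLP fails. ∎

## 7. Proof of Theorem A

For part 2, unimodality holds for $r\le2$ by [HMNW], for $r=3$ and $t\le4$ by Theorem D, and for $(4,1)$ by Theorem C. It fails for $(4,2)$ by Theorem E, and in all remaining cases by [BI, We].

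For part 1, the non-unimodal h-vectors cover $r\ge5$, and also $r=4$ with $t\ge2$. Theorem B covers $r=3$ with $t\ge2$. Conversely, the WLP always holds for $r\le2$. For $(3,1)$ and $(4,1)$, every level h-vector is an SI-sequence, by [St] and Theorem C. By [Ha], it is then the h-vector of a Gorenstein algebra with the WLP. ∎
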